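\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\Y{\mathcal{Y}}
\def\eps{\varepsilon}
\def\bw{\mathbf{w}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{\bf Mathematical derivation of viscous shallow-water equations with a moving shoreline}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We derive the viscous shallow-water equations \emph{with dry areas} from the three-dimensional free surface Navier-Stokes equations. The fluid has no surface tension, slips with friction on an arbitrary smooth bottom, and wets only part of it. The shoreline is thus a moving contact line for the Navier-Stokes equations and a vacuum boundary for the limit system. We first prove that this contact line problem is well posed, on a time interval independent of the aspect ratio $\eps$, for initial velocities bounded in $H^2$. We then prove that the solution exists, and converges, on every time interval on which the shallow-water solution is regular. That solution may be large, and the initial velocities need only converge in $L^2$. The shoreline, the rescaled contact angle and the depth all converge, the depth in relative error up to the shoreline. For prepared data the error is $O(\eps^2)$. The proof uses Lagrangian coordinates and rests on a regularity estimate for the Stokes problem in a domain with a sharp edge, whose constant stays bounded when the angle of the edge tends to zero.

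\section{Introduction}

This paper concerns a thin layer of viscous fluid which covers only part of the bottom: a flood advancing over dry ground, a wave running up a beach, a spreading puddle. Such flows are commonly described by the viscous shallow-water equations, obtained formally in \cite{GP}, \cite{Ma}; see also the review \cite{ODB}. The viscosity of this system is proportional to the depth. Much of its mathematical theory, starting with {\sc D. Bresch} and {\sc B. Desjardins} \cite{BD}, is therefore devoted to what happens when the depth vanishes. We ask whether the system still describes the Navier-Stokes flow there.

The local theory of viscous free surface flows goes back to {\sc V.A. Solonnikov} \cite{So} and {\sc J.T. Beale} \cite{Be}. The closest earlier work is that of {\sc D. Bresch} and {\sc P. Noble} \cite{BN}. They justified the viscous shallow-water equations without surface tension for a layer of nearly constant depth, and for initial velocities close in $H^2$ to an approximate solution. More recently, {\sc N. Stevenson} and {\sc I. Tice} \cite{ST} justified the limit for two-dimensional travelling bores. In both works the depth is bounded from below.

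The limit system with a depth vanishing like the distance to a free boundary has been studied on its own. {\sc H.-L. Li}, {\sc Y. Wang} and {\sc Z. Xin} \cite{LWX1}, \cite{LWX2} proved local well-posedness for frictionless versions of it. Global results in one dimension or with radial symmetry are in \cite{XZZ}, \cite{CZZ}, and the inviscid shoreline problem is treated in \cite{LM}. For the Stokes and Navier-Stokes equations, contact lines have been studied with surface tension and a condition on the contact angle, for instance in \cite{Sch}, \cite{GT}. A thin film limit with a contact point was proved for Darcy flow by {\sc H. Kn\"upfer} and {\sc N. Masmoudi} \cite{KM}. To our knowledge, the viscous shallow-water equations have not been derived in the presence of a shoreline. Nor do we know of an existence theorem for the three-dimensional Navier-Stokes problem to be compared with them, in which there is no surface tension and the contact angle is free.

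We prove both results (Theorems \ref{th:local} and \ref{th:main}, Corollary \ref{cor}). The main difficulty is that the fluid domain has an edge, whose angle is of order $\eps$. Lagrangian coordinates require a Lipschitz velocity up to this edge, with bounds independent of $\eps$. The classical theory of elliptic problems near edges \cite{Ko}, \cite{MR} concerns a fixed angle. We show that the small angle is in fact helpful. In a thin wedge the stress depends on the data in an almost local way, a form of Saint-Venant's principle. The solution can then be compared, at each distance from the edge, with an exact polynomial solution. This gives $H^k$ estimates of every order, uniformly in $\eps$ (Proposition \ref{pr:stokes}). Weighted norms and polynomial subtraction are borrowed from {\sc V.A. Kondrat'ev} \cite{Ko}, and the comparison at each scale is in the spirit of Campanato's method. The Lagrangian scheme with one time derivative follows \cite{CS} and \cite{BN}.

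Section 2 presents the equations, the approximate solution and the results. Section 3 contains the estimates in thin domains and the linear theory. The theorems are proved in Section 4, and Section 5 draws some conclusions.

\section{Navier-Stokes equations with a shoreline and viscous shallow-water approximation}

\subsection{The equations and an existence theorem for the shallow-water system}

Points of $\R^3$ are written $(x,x_3)$ with $x\in\R^2$, and vectors $u=(u_H,u_3)$. The bottom is $x_3=\eps b(x)$, where $b$ is smooth with bounded derivatives. We fix $\nu>0$, $g\ge0$ and $\gamma\ge0$, and use the scaling of \cite{GP}, \cite{BN}. With $D(u)=\frac12(\nabla u+\nabla u^T)$ and $\mathbb S=2\nu D(u)-pI$, the equations in the fluid are
\begin{equation}\label{ns}
\partial_tu+u\cdot\nabla u=\dv\mathbb S-\frac g\eps\,e_3,\qquad \dv u=0 .
\end{equation}
The fluid domain is transported by $u$. If $n$ is its outer normal,
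\begin{equation}\label{bc}
\begin{aligned}
&\mathbb Sn=0&&\text{on the free surface},\\
&u\cdot n=0,\quad(\mathbb Sn)_{\rm tan}=-\eps\gamma u&&\text{on the wet part of the bottom}.
\end{aligned}
\end{equation}
Nothing is imposed on the line where these two surfaces meet.

A \emph{profile} is a pair $(\omega,h)$, where $\omega\subset\R^2$ is a smooth bounded connected open set and $h$ is smooth on $\overline\omega$, with
$$h>0\ \text{ in }\omega,\qquad h=0\ \text{ and }\ \nabla h\ne0\ \text{ on }\partial\omega .$$
It defines the domain
$$\mathcal O_\eps(\omega,h)=\{x\in\omega,\ \eps b<x_3<\eps(b+h)\}.$$
We fix a $C^\infty$ profile $(\omega_0,h_0)$, and the fluid initially fills $\mathcal O_\eps(\omega_0,h_0)$. An initial velocity $u_{in}\in H^2$ is \emph{admissible} if it is divergence free, tangent to the bottom, and satisfies the tangential parts of the two stress conditions in \eqref{bc}.

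The viscous shallow-water system is posed in a moving region $\omega(t)$:
\begin{equation}\label{sw}
\begin{aligned}
&\partial_th+\dv(hU)=0,\\
&h(\partial_tU+U\cdot\nabla U)+gh\nabla(h+b)=\dv\big(2\nu h\,(D(U)+\dv U\,I)\big)-\gamma U .
\end{aligned}
\end{equation}
We call a solution \emph{regular on $[0,T]$} if the flow $X$ of $U$ belongs to $C^{20}([0,T]\times\overline\omega_0)$, each $X(t)$ is a diffeomorphism of $\overline\omega_0$ onto $\overline{\omega(t)}$, and $h(t,X)=h_0/J$ with $J=\det\nabla X$. We make no attempt to lower the number 20. On the shoreline $\partial\omega(t)$, the second equation of \eqref{sw} reduces to
\begin{equation}\label{robin}
2\nu\,(D(U)+\dv U\,I)\nabla h=\gamma U .
\end{equation}

A velocity $U_0\in C^\infty(\overline\omega_0)$ is \emph{compatible} if all the derivatives $\partial_t^jX(0)$, computed in $\omega_0$ from \eqref{sw}, extend smoothly to $\overline\omega_0$. This amounts to \eqref{robin} and its time derivatives at $t=0$. The $j$-th of these conditions expresses the normal derivative of order $2j+1$ of $U_0$ through normal derivatives of lower order. Indeed, if $d$ is the distance to $\partial\omega_0$, the leading operator is $d^{-1}\partial_d\,d\,\partial_d$, multiplied by $4\nu$ on the normal component and by $\nu$ on the tangential one, and it maps $d^i$ to $i^2d^{i-2}$. Hence any smooth $U_0$ can be made compatible by a change in an arbitrarily thin neighbourhood of the shoreline.

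\begin{theorem}\label{th:sw}
Let $U_0$ be compatible. For every $m\ge20$ there are $T>0$ and a regular solution of \eqref{sw} on $[0,T]$, with data $(h_0,U_0)$, such that $X\in C^m([0,T]\times\overline\omega_0)$.
\end{theorem}

The results of \cite{LWX1}, \cite{LWX2} do not cover this viscous tensor with friction, so a proof is given in Section \ref{sec:sw}.

\subsection{The approximate solution}

We flatten the bottom with $z=x_3-\eps b(x)$ and put
$$\Psi(x,z)=(x,z+\eps b(x)),\qquad B=\nabla\Psi,\qquad \Omega_\eps(\omega,h)=\{x\in\omega,\ 0<z<\eps h\}.$$
The map $\Psi$ preserves volume. The correspondence $\varphi\mapsto B\varphi$ preserves the divergence, and sends fields with $\varphi_3=0$ on $\{z=0\}$ to fields tangent to the bottom. It changes Sobolev norms by a factor $1+O(\eps)$. We use it to identify fields on $\Omega_\eps$ and on $\mathcal O_\eps$.

Let $(h,U)$ be a regular solution on $[0,T]$, extended to compactly supported functions of the same regularity on $[0,T]\times\R^2$. We look for
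$$u^a=\Big(v,\ \eps\nabla b\cdot v-\int_0^z\dv_xv\,dz\Big),\qquad v=\sum_{j=0}^4v_jz^j,\qquad P^a=\sum_{j=0}^3P_jz^j,$$
with pressure $p^a=P^a-gx_3/\eps$ and
$$v_0=U,\qquad P_0=g(h+b)-2\nu\dv U .$$
The field $u^a$ is divergence free and tangent to the bottom. The friction condition determines $v_1$. For $j=0,1,2$ we then cancel the coefficient of $z^j$ in
$$f^a=\partial_tu^a+u^a\cdot\nabla u^a+\nabla P^a-\nu\Delta u^a .$$
This is a linear algebraic system for $(v_{j+2},P_{j+1})$, diagonal and invertible at $\eps=0$. All the coefficients are thus smooth in $\eps$ near $0$, and $f^a$ is a polynomial in $z$ divisible by $z^3$. Let $\xi^a(t)$ be the flow of $u^a$, written in the coordinates $(x,z)$. Its derivatives are bounded independently of $\eps$.

\begin{lemma}\label{le:app}
The map $\xi^a(t)$ sends $\Omega_\eps(\omega_0,h_0)$ onto $\Omega_\eps(\omega^a(t),h^a(t))$, where $(\omega^a,h^a)$ is a profile depending smoothly on $\eps^2$ and equal to $(\omega,h)$ at $\eps=0$. Moreover $\xi^a_H=X+O(\eps^2)$ and $\partial_z\xi_3^a=J^{-1}+O(\eps^2)$. On the upper boundary, the traction $\tau=\mathbb S^aN$, with $N=(-\eps\nabla(b+h^a),1)$, satisfies
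$$\tau_H=O(\eps^3),\qquad \tau_3=O(\eps^2).$$
These bounds are preserved by differentiation in $t$ and along the upper boundary.
\end{lemma}

\begin{proof}
The construction is invariant under $(\eps,z,u_3)\mapsto(-\eps,-z,-u_3)$. In the variables $(x,\tilde z)$ with $\tilde z=z/\eps$, the velocity field is therefore a smooth even function of $\eps$. At $\eps=0$ it equals $(U,-\tilde z\dv U)$, whose flow is $(X,\tilde z/J)$. This gives the assertions on $\xi^a$. It also shows that $\tau_3$ and $\tau_H/\eps$ are smooth and even in $\eps$, so it suffices to evaluate them at $\eps=0$. There,
$$\mathbb S^a_{33}=-g(h-\tilde z),\qquad \mathbb S^a_{HH}=2\nu(D(U)+\dv U\,I)-g(h-\tilde z)I .$$
Hence $\tau_3=0$ at $\eps=0$. On the bottom, the horizontal part of $\mathbb S^a(-\eps\nabla b,1)$ is $\eps(\gamma U+gh\nabla b)+O(\eps^3)$. Integrating the horizontal momentum equation across the layer, we find at $\eps=0$
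$$\tau_H/\eps=h(\partial_tU+U\cdot\nabla U)-\dv\int_0^h\mathbb S^a_{HH}\,d\tilde z+\gamma U+gh\nabla b .$$
This vanishes by \eqref{sw}.
\end{proof}

\subsection{Reduction to a fixed domain and main results}

On a domain $\Omega_\eps$ or $\mathcal O_\eps$ we use the normalized scalar product and norms
$$(f_1,f_2)=\frac1\eps\int f_1\cdot f_2,\qquad \|f\|_k^2=\sum_{j\le k}(\nabla^jf,\nabla^jf).$$
A smooth function independent of $\eps$ thus has norms of order one. We write $\langle f\rangle$ for the vertical mean of $f$. We need the following spaces.
\begin{itemize}
\item $W=(H^1)^3$, and $V$ is the subspace of fields tangent to the bottom. $\Pi$ is the space of $H^2$ functions vanishing on the upper boundary. Duals are taken with respect to $(\cdot,\cdot)$.
\item $\Y^0=V'$. For $k\ge1$, $\Y^k$ is the space of functionals $\ell(\varphi)=(f,\varphi)+(\Sigma,\nabla\varphi)$ on $V$, with norm $\inf(\|f\|_{k-1}+\|\Sigma\|_k)$.
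\item For a time interval $I$, $\E(I)$ is the space of pairs $\bw=(w,r)$, with $w(t)\in V$, and $\F(I)$ is the space of pairs $(\ell,\sigma)$, for which the following norms are finite:
\end{itemize}
\begin{align*}
\|\bw\|_{\E(I)}^2&=\sup_I\big(\|w\|_2^2+\|w_t\|_0^2+\|r\|_1^2\big)+\int_I\|w\|_3^2+\|w_t\|_1^2+\|w_{tt}\|_{W'}^2+\|r\|_2^2+\|r_t\|_0^2,\\
\|(\ell,\sigma)\|_{\F(I)}^2&=\sup_I\big(\|\ell\|_{\Y^1}^2+\|\sigma\|_1^2\big)+\int_I\|\ell\|_{\Y^2}^2+\|\ell_t\|_{V'}^2+\|\sigma\|_2^2+\|\sigma_t\|_0^2+\|\sigma_{tt}\|_{\Pi'}^2 .
\end{align*}

Let $\Omega=\Omega_\eps(\omega_0,h_0)$. We write the position of the particle with label $(x,z)\in\Omega$ as $\eta=\Psi\circ\xi$, where $\xi(0)={\rm id}$ and $\xi_3=0$ on $\{z=0\}$. We set $u=\partial_t\eta$ and $A=(\nabla\eta)^{-1}$, and from now on $B$ is evaluated at $\xi$. The function
$$\mathcal H=b(\xi_H)+h_0\langle\partial_z\xi_3\rangle$$
equals $\eta_3/\eps$ on the free surface. We remove the singular gravity term by writing $p=q+g(\mathcal H-\eta_3/\eps)$. Then \eqref{ns}, \eqref{bc} become
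\begin{equation}\label{lag}
\Phi(\xi,q)=0,\qquad \xi_t(0)=u_{in},
\end{equation}
where $\Phi=(\ell,\sigma)$ is given by $\sigma=\partial_t\det\nabla\xi$ and, for $\varphi\in V$,
\begin{align*}
\ell(\varphi)={}&\big(u_t+gA^T\nabla\mathcal H,\,B\varphi\big)+\big(2\nu\,{\rm sym}(\nabla u\,A)-qI,\,\nabla(B\varphi)A\big)\\
&+\gamma\int_{\omega_0}\big(j\,u\cdot B\varphi\big)\big|_{z=0}\,dx .
\end{align*}
Here $j=(1+\eps^2|\nabla b(\xi_H)|^2)^{1/2}\det\nabla_x\xi_H$ is the area element of the bottom. A \emph{solution on $[0,T]$} is a pair satisfying \eqref{lag}, such that $(\xi_t,q)\in\E([0,T])$ and each $\xi(t)$ is a $C^1$ embedding of $\overline\Omega$. The approximate solution corresponds to $\xi^a$ and to $q^a=P^a\circ\xi^a-g\mathcal H^a$, where $\mathcal H^a$ is built from $\xi^a$.

\begin{theorem}\label{th:local}
For every $M>0$ there are $\eps_0,T_0,C>0$ with the following property. If $\eps\le\eps_0$ and $u_{in}$ is admissible with $\|u_{in}\|_2\le M$, then \eqref{lag} has a unique solution on $[0,T_0]$, and $\|(\xi_t,q)\|_{\E([0,T_0])}\le C$.
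\end{theorem}

The main result of the paper is the following.

\begin{theorem}\label{th:main}
Let $(h,U)$ be any regular solution of \eqref{sw} on $[0,T]$, with data $(h_0,U_0)$, and let $M>0$. There are $\delta,C>0$ with the following property. Let $u_{in}$ be admissible, and assume one of the two conditions
\begin{itemize}
\item[(a)] $\|u_{in}\|_2\le M$ and $e:=\eps+\|u_{in,H}-U_0\|_0\le\delta$; in this case put $\mu=e^{1/4}$;
\item[(b)] $\mu:=\eps^2+\|u_{in}-u^a(0)\|_2\le\delta$.
\end{itemize}
Then \eqref{lag} has a unique solution on the whole interval $[0,T]$. It satisfies $\|(\xi_t,q)\|_{\E([0,T])}\le C$ and
\begin{equation}\label{err}
\sup_{[0,T]}\big(\|\xi-\xi^a\|_3+\|\xi_t-\xi^a_t\|_{L^\infty}\big)\le C\mu .
\end{equation}
In case (b) one also has $\|(\xi_t-\xi_t^a,q-q^a)\|_{\E([0,T])}\le C\mu$. Finally, for every small $\eps$ there are admissible data satisfying (b) with $\mu\le C\eps^2$.
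\end{theorem}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{th:main}, the fluid fills at time $t$ a domain $\mathcal O_\eps(\omega^\eps(t),h^\eps(t))$, with $\partial\omega^\eps(t)$ and $h^\eps(t)$ of class $C^1$. There are diffeomorphisms $X^\eps(t):\overline\omega_0\to\overline{\omega^\eps(t)}$ such that, uniformly on $[0,T]$,
$$\|X^\eps-X\|_{C^1(\overline\omega_0)}+\sup_{\omega_0}\Big|\frac{h^\eps\circ X^\eps}{h\circ X}-1\Big|+\sup_{\partial\omega_0}\big|\nabla h^\eps\circ X^\eps-\nabla h\circ X\big|\le C\mu .$$
The horizontal velocity of the particle with label $(x,z)$ differs from $U(t,X(t,x))$ by at most $C\mu$.
\end{corollary}

The three terms measure the errors on the shoreline, on the relative depth and on the rescaled contact angle. No smallness is required of $U$, $\nabla h$, $b$ or $T$.

\section{Linearized Navier-Stokes equations around the approximate solution}

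The notation $\lesssim$ hides constants independent of $\eps$, which is always assumed small. The constants of Sections \ref{sec:thin} and \ref{sec:frozen} depend on finitely many derivatives of the profile and on a lower bound for $h+|\nabla h|$. They are therefore uniform for the profiles $(\omega^a(t),h^a(t))$.

\subsection{Estimates in thin domains with an edge}\label{sec:thin}

\subsubsection{Sobolev inequalities and boundary terms}

The substitution $z=\eps\tilde z$ maps $\Omega_\eps$ onto the fixed Lipschitz domain $\Omega_1$, and the $H^k(\Omega_1)$ norm is bounded by $\|\cdot\|_k$. So the embeddings $H^1\subset L^6$ and $H^2\subset C^0$ are uniform in $\eps$ for the normalized measure, and $\|f\|_{L^\infty}^2\lesssim\|f\|_1\|f\|_2$. It follows that multiplication is uniformly bounded between the spaces
\begin{equation}\label{prod}
H^2\times H^k\to H^k\ \ (k\le2),\quad H^1\times H^1\to L^2,\quad H^2\times W'\to W',\quad H^1\times L^2\to W' .
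\end{equation}
Differentiating $\langle f\rangle=\int_0^1f(x,\eps h(x)y)\,dy$ gives $\|\langle f\rangle\|_k\lesssim\|f\|_k$.

\begin{lemma}\label{le:trace}
Let $k\ge1$ and $G\in H^k(\Omega_\eps)$. The functionals $\varphi\mapsto\int_\omega(G\cdot\varphi)|_{z=0}\,dx$ and $\varphi\mapsto\int_\omega(G\cdot\varphi)|_{z=\eps h}\,dx$ have norm $\lesssim\|G\|_k$ in $\Y^k$.
\end{lemma}

\begin{proof}
Let $\chi(x)$ equal $1$ near $\partial\omega$ and be supported where $\nabla h\neq0$. The field
$$\Xi=\Big(-\chi\frac{\nabla h}{|\nabla h|^2},\ -\eps+z\,\frac{1-\chi}h\Big)$$
has uniformly bounded derivatives. It is tangent to the upper boundary and its outward flux through the bottom is $\eps\,dx$. The first functional is therefore $\eps^{-1}\int\dv(\Xi\,(G\cdot\varphi))$, which has the required form. For the second one, use $\Xi+\eps e_3$.
\end{proof}

\subsubsection{Korn inequality, pressure and projection}

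Let $Q$ be the orthogonal projection of $L^2(\mathcal O_\eps)^3$ onto the gradients of $H^1$ functions vanishing on the upper boundary. Put $P=I-Q$ and $V_0=\{u\in V:\dv u=0\}$. For $\sigma\in L^2$ let $R\sigma=\nabla\pi$, where $\Delta\pi=\sigma$, $\pi=0$ on the upper boundary and $\partial_n\pi=0$ on the bottom. If $G$ is tangent to the bottom, then $QG=R\dv G$.

\begin{proposition}\label{pr:korn}
On $\mathcal O_\eps(\omega,h)$ the following hold.
\begin{itemize}
\item[(i)] $\|u\|_1\lesssim\|D(u)\|_0+\|u\|_0$ for $u\in V$.
\item[(ii)] Every $\sigma\in L^2$ is the divergence of some $\varphi\in V$ with $\|\varphi\|_1\lesssim\|\sigma\|_0$.
\item[(iii)] $\|R\sigma\|_1\lesssim\|\sigma\|_0$, $\ \|Q\varphi\|_1\lesssim\|\varphi\|_1$ for $\varphi\in W$, and $\|R\sigma\|_{W'}\lesssim\|\sigma\|_{\Pi'}$.
\end{itemize}
\end{proposition}

\begin{proof}
Call \emph{block} the part of the domain lying over a disc $\{|x-x_0|<\eps h(x_0)\}$. After a dilation, every block is an $O(\eps)$ perturbation of a unit cylinder, however close $x_0$ is to the shoreline. We cover the domain by blocks with bounded overlap. For (i) and (ii) we may take $b=0$, since flattening preserves the divergence and changes $D(u)$ by $O(\eps)\|u\|_1$.

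(i) On a block, Korn's inequality approximates $u$ by a rigid motion. The condition $u_3=0$ on the bottom controls the components of this motion that tilt the vertical axis. Summing over blocks gives $\|\partial_zu_H\|_0+\|\nabla u_3\|_0\lesssim\|D(u)\|_0$. Korn's inequality on $\Omega_1$, applied to the field $(u_H,0)$, then gives
$$\|\nabla_xu_H\|_0\lesssim\|D(u)\|_0+\eps\|\partial_zu_H\|_0+\|u\|_0 .$$

(ii) Split $\sigma$ into pieces with disjoint supports, each contained in a block. On each block solve the divergence equation with a field vanishing on the bottom and on the lateral side. No mean value condition arises, since the top is free. Then add these fields.

(iii) Put $\rho=\eps h$ and $N_b=(-\eps\nabla b,1)$. Consider $\Delta\pi=\sigma$, with $\pi=0$ on the upper boundary and $N_b\cdot\nabla\pi=\kappa$ on the bottom, where $\kappa\in H^1(\mathcal O_\eps)$. We claim that
\begin{equation}\label{lap}
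\|\pi\|_2\lesssim\|\sigma\|_0+\|\kappa/\rho\|_0+\|\nabla\kappa\|_0 .
\end{equation}
Test the equation with $\pi/(\rho+s)^2$ and let $s\downarrow0$. Poincar\'e's inequality holds with constant $\rho$ on each vertical segment, and $|\nabla\rho|\lesssim\eps$, so the terms containing $\nabla\rho$ are absorbed. With the trace inequality on blocks, this bounds $\|\nabla\pi/\rho\|_0+\|\pi/\rho^2\|_0$ by the right side of \eqref{lap}. Local $H^2$ estimates on blocks complete the proof of \eqref{lap}. The case $\kappa=0$ is the first estimate in (iii).

Now let $\varphi\in W$ and $\psi=N_b\cdot\varphi$. Glue the means of $\psi$ over the blocks by a partition of unity in $x$. By Poincar\'e's inequality, the resulting function $\tilde\psi$ satisfies
$$\|\tilde\psi\|_1+\|\rho\nabla^2\tilde\psi\|_0+\|(\psi-\tilde\psi)/\rho\|_0\lesssim\|\varphi\|_1 .$$
Set $\pi_0=\vartheta\tilde\psi$ with $\vartheta=(x_3-\eps(b+h))/(1+\eps^2\nabla b\cdot\nabla(b+h))$. Then $\vartheta=O(\rho)$ and $N_b\cdot\nabla\vartheta=1+O(\rho)$, and $\|\pi_0\|_2\lesssim\|\varphi\|_1$. We have $Q\varphi=\nabla\pi_0+\nabla\pi$, where $\pi$ solves the problem above with $\sigma=\dv(\varphi-\nabla\pi_0)$ and $\kappa=N_b\cdot(\varphi-\nabla\pi_0)$. By \eqref{lap}, $Q\varphi=\nabla\pi_\varphi$ with $\|\pi_\varphi\|_2\lesssim\|\varphi\|_1$. The last estimate follows from $(R\sigma,\varphi)=-(\sigma,\pi_\varphi)$.
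\end{proof}

In particular $P$ maps $W$ boundedly onto $V_0$, and $V_0$ is dense in $PL^2$.

\subsubsection{The Stokes problem in a thin wedge}

In this part $x$ is a single variable, $K=\{(x,z):0<z<\theta x\}$, $\nabla=(\partial_x,0,\partial_z)$, and $\|\cdot\|$ is the norm of $L^2(K)$. The field $u$ still has three components, with $u_3=0$ on $\{z=0\}$. We consider
\begin{equation}\label{wedge}
\int_K(2\nu D(u)-pI-\Sigma):\nabla\varphi=\int_Kf\cdot\varphi,\qquad\dv u=\sigma ,
\end{equation}
for all $\varphi\in H^1(K)$ with bounded support and $\varphi_3=0$ on $\{z=0\}$. We write $E=(\nabla u,p)$.

We shall use the following consequence of the Stokes equations, valid also in three dimensions:
\begin{equation}\label{ode}
\partial_zE=\mathsf L\,\nabla_xE+\mathsf L'(\nabla\Sigma,\nabla\sigma,f),
\end{equation}
with constant matrices $\mathsf L,\mathsf L'$. Indeed, the divergence equation gives $\partial_z^2u_3$, the horizontal momentum equations give $\partial_z^2u_H$, and the vertical one gives $\partial_zp$.

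\begin{lemma}\label{le:wedge}
Let $k\ge1$. There are $\theta_k,C_k>0$ with the following property. If $\theta\le\theta_k$, if $\Sigma,\sigma\in H^k(K)$ and $f\in H^{k-1}(K)$, and if $(u,p)$ solves \eqref{wedge} with $E\in L^2(K)$, then
$$\|\nabla^kE\|\le C_k\big(\|\nabla^k\Sigma\|+\|\nabla^k\sigma\|+\|\nabla^{k-1}f\|\big).$$
\end{lemma}

\begin{proof}
All constants below are independent of $\theta$. In Steps 1--3 we consider solutions and data that are only locally in the stated spaces, up to and including the vertex.

\smallskip\noindent{\it Step 1: Localization of the stress.} Assume $f=0$. Let $\chi(x)>0$ be constant near $0$, with $|x\chi'|\le(k+1)\chi$, and assume $\chi E\in L^2$. We claim that
\begin{equation}\label{sv}
\|\chi E\|\lesssim\|\chi\Sigma\|+\|\chi\sigma\| .
\end{equation}
On a block $K\cap\{x_0<x<(1+\theta)x_0\}$, the arguments of Proposition \ref{pr:korn} bound $\nabla u$ by $D(u)$, and $p$ by $\nabla u$ and $\Sigma$. The weight is almost constant on each block, so
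$$\|\chi E\|\lesssim\|\chi D(u)\|+\|\chi\Sigma\| .$$
Now test \eqref{wedge} with
$$\varphi=\chi^2u+\Big(\int_x^\infty(\chi^2)'\langle u_H\rangle\,dx,\ 0\Big).$$
Here $\chi$ is first cut off at infinity, and the cutoff is removed in the resulting identity. We have
$$\nabla\varphi=\chi^2\nabla u+(\chi^2)'\,(u_H-\langle u_H\rangle,u_3)\otimes e_1 .$$
On a vertical segment, the $L^2$ norm of $(u_H-\langle u_H\rangle,u_3)$ is at most $\theta x$ times that of $\partial_zu$. Hence
$$\|\chi D(u)\|^2\lesssim\big(\|\chi\Sigma\|+\|\chi\sigma\|\big)\|\chi E\|+\theta\|\chi E\|^2 ,$$
and \eqref{sv} follows for small $\theta$.

For $r>0$ let $\chi_r=(x/r)^{-1/2}$ if $x\le r$, and $\chi_r=(x/r)^{-k-1}$ if $x\ge r$. Applying \eqref{sv} to $\min(\chi_r,n)$ and letting $n\to\infty$, we obtain \eqref{sv} for $\chi_r$. This requires only that $\min(\chi_r,1)E\in L^2$.

\smallskip\noindent{\it Step 2: Weighted derivatives.} Let $\mathbf x=(x,0,z)$ and $Z=\mathbf x\cdot\nabla$. The force $f$ can be absorbed into $\Sigma$ by adding
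$$\Sigma_f=-\Big(\int_0^1f(s\mathbf x)\,s\,ds\Big)\otimes\mathbf x ,$$
because $-\dv\Sigma_f=f$ and $\mathbf x$ is tangent to both faces. Since $\chi_r(x)\le s^{1/2}\chi_r(sx)$ for $s\le1$, Minkowski's inequality gives $\|\chi_r\Sigma_f\|\lesssim\|\chi_rxf\|$. Moreover $(Z+1)\Sigma_f=-f\otimes\mathbf x$. The problem without force is invariant under dilations. Difference quotients and \eqref{sv} therefore bound $\chi_rZ^iE$ for $i\le k$.

The operator $Z(Z-1)\cdots(Z-i+1)$ differs from $x^i\partial_x^i$ by derivatives of order $i$ with coefficients $O(\theta x^i)$. By \eqref{ode}, all derivatives of $E$ of order $i$ are controlled pointwise by $\partial_x^iE$ and the data. For small $\theta$ we obtain
\begin{equation}\label{kon}
\sum_{i\le k}\|\chi_rx^i\nabla^iE\|\lesssim\sum_{i\le k}\|\chi_rx^i\nabla^i(\Sigma,\sigma)\|+\sum_{i<k}\|\chi_rx^{i+1}\nabla^if\| .
\end{equation}

\smallskip\noindent{\it Step 3: Polynomial solutions.} Let $0\le i<k$. Consider homogeneous polynomials $u$ of degree $i+1$, with $u_3=0$ on $\{z=0\}$, and $p$ of degree $i$. They form a space of dimension $4i+6$. In strong form, \eqref{wedge} imposes $3i$ conditions through the momentum equations, $i+1$ through the divergence, $2$ on the bottom and $3$ on the upper face. This is again $4i+6$. By \eqref{sv}, the homogeneous system has only the zero solution. So if $\Sigma,\sigma$ are polynomials of degree $\le k-1$ and $f$ is a polynomial of degree $\le k-2$, there is a polynomial solution, and it satisfies $\nabla^kE=0$.

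\smallskip\noindent{\it Step 4: Summation over scales.} For $l\in\mathbb Z$ put
$$K_l=K\cap\{2^l<x<2^{l+2}\},\qquad \alpha_l=\|\nabla^k(\Sigma,\sigma)\|_{L^2(K_l)}+\|\nabla^{k-1}f\|_{L^2(K_l)} .$$
The set $K_l$ is convex, so its Poincar\'e constant is bounded by its diameter, however thin it is \cite{PW}. Hence there is a polynomial $\Sigma_l$ of degree $\le k-1$ with
$$\|\nabla^i(\Sigma-\Sigma_l)\|_{L^2(K_l)}\lesssim2^{l(k-i)}\alpha_l\qquad(i\le k).$$
Define $\sigma_l$ and $f_l$ in the same way, with $k-1$ in place of $k$ for $f$ (and $f_l=0$ if $k=1$). Comparing on $K_l\cap K_{l+1}$, we see that the coefficients of degree $i$ of $\Sigma_l-\Sigma_{l+1}$ are
$$O\big(2^{l(k-i)}|K_l|^{-1/2}(\alpha_l+\alpha_{l+1})\big).$$

Fix $n\in\mathbb Z$ and take $r=2^n$. On each $K_m$, write $\Sigma-\Sigma_n$ as $\Sigma-\Sigma_m$ plus a telescoping sum, and estimate the right side of \eqref{kon}. For $l<n$, the difference $\Sigma_l-\Sigma_{l+1}$ occurs only where $x\lesssim2^l$, and contributes $\lesssim2^{(n-l)/2}2^{lk}(\alpha_l+\alpha_{l+1})$. For $l\ge n$ it occurs only where $x\gtrsim2^l$, and contributes $\lesssim2^{(n-l)(k+1)}2^{lk}(\alpha_l+\alpha_{l+1})$. The terms $\Sigma-\Sigma_m$ obey the same bounds with $l=m$, and $\sigma$ and $f$ are treated alike.

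Subtract from $(u,p)$ the polynomial solution with data $(\Sigma_n,\sigma_n,f_n)$. This does not change $\nabla^kE$. Thus \eqref{kon} gives
$$\|\nabla^kE\|_{L^2(K_n)}\lesssim\sum_l2^{-|l-n|/2}\alpha_l ,$$
and Young's inequality in $\ell^2(\mathbb Z)$ concludes the proof.
\end{proof}

\subsubsection{Uniform regularity for the Stokes problem}

On $\mathcal O_\eps(\omega,h)$ define
$$a(u,\varphi)=2\nu\,(D(u),D(\varphi))+\gamma\int_{\rm bottom}u\cdot\varphi\,dS .$$

\begin{proposition}\label{pr:stokes}
Let $k\ge0$ and let $\eps$ be small enough, depending on $k$. For $\ell\in\Y^k$ and $\sigma\in H^k$, the problem
$$(u,\varphi)+a(u,\varphi)-(p,\dv\varphi)=\ell(\varphi)\quad(\varphi\in V),\qquad\dv u=\sigma$$
has a unique solution $(u,p)\in V\times L^2$, and
$$\|u\|_{k+1}+\|p\|_k\lesssim\|\ell\|_{\Y^k}+\|\sigma\|_k .$$
\end{proposition}

\begin{proof}
For $k=0$, use the Lax-Milgram theorem, Proposition \ref{pr:korn} (i), (ii) and Lemma \ref{le:trace}. For $k\ge1$ it is enough to treat $b=0$ and $\gamma=0$. Indeed, flattening the bottom changes the operator by $O(\eps)$ in norm, and by Lemma \ref{le:trace} the friction term is bounded in $\Y^k$ by $\|u\|_k$.

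We argue by induction. Assume the result for $k-1$, and let the data have norm at most $1$ at level $k$. Then $\|u\|_k+\|E\|_{k-1}\lesssim1$, where $E=(\nabla u,p)$. We include the term $(u,\varphi)$ in the force $f$.

\smallskip\noindent{\it Tangential derivatives.} Let $\beta$ be a smooth vector field on $\overline\omega$, tangent to $\partial\omega$. The field
$$Z_\beta=\beta\cdot\nabla_x+\frac{\beta\cdot\nabla h}{h}\,z\,\partial_z$$
has uniformly smooth coefficients and is tangent to both faces of $\Omega_\eps$. Compose $(u,p)$ with its flow, component by component; this preserves $V$. The difference quotients solve the same problem. Their data are the difference quotients of the original data, plus smooth multiples of the transported $(u,E)$ and data. All these are bounded in $\Y^{k-1}\times H^{k-1}$. For $k=1$, the derivative falling on $f$ is moved onto $\varphi$. The induction hypothesis gives
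\begin{equation}\label{tan}
\|Z_\beta u\|_k+\|Z_\beta E\|_{k-1}\lesssim1 .
\end{equation}
Take $\beta=he_1$ and $\beta=he_2$. Then \eqref{tan} controls $h\nabla_x\nabla^{k-1}E+z\nabla h\,\partial_z\nabla^{k-1}E$ in $L^2$. Since $z\le\eps h$, equation \eqref{ode} allows us to solve pointwise for $h\nabla^kE$. Hence
\begin{equation}\label{hE}
\|h\nabla^kE\|_0\lesssim1 .
\end{equation}
This proves the estimate away from the shoreline.

\smallskip\noindent{\it Near the shoreline.} Use coordinates $(x_1,s)$, where $x_1$ is the distance to $\partial\omega$ and $s$ is the arc length along $\partial\omega$. Write $h=\vartheta(s)\,x_1\,m(x_1,s)$ with $m(0,s)=1$, and put $z=mz'$. Each slice $s={\rm const}$ becomes part of a wedge with $\theta=\eps\vartheta(s)$. Express horizontal vectors in the orthonormal frame associated with $(x_1,s)$, and let $Z_s$ be the field $Z_\beta$ with $\beta=\partial_s$ near $\partial\omega$.

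In these variables, the derivatives along the frame equal $(\partial_{x_1},Z_s,\partial_{z'})$, up to first order operators whose coefficients are smooth and $O(x_1)$. The Jacobian is $1+O(x_1)$, and differentiating the frame produces terms of order zero. Multiply $(u,p)$ by a cutoff in $x_1$, and integrate by parts the terms containing $Z_s\varphi$. No boundary term appears, since $Z_s$ is tangent to both faces. On almost every slice we obtain \eqref{wedge}, with new data of the following kind.
\begin{itemize}
\item The new $\Sigma$ and $\sigma$ are combinations, with smooth coefficients, of $\Sigma,\sigma,u,Z_su$ and of terms $cE$ with $c$ smooth and $|c|\lesssim x_1$.
\item The new $f$ is a combination of $f,u,E,\Sigma,Z_sE,Z_s\Sigma$.
\end{itemize}
By \eqref{tan} and \eqref{hE}, these data are bounded in $H^k$ and in $H^{k-1}$ respectively. We apply Lemma \ref{le:wedge} on each slice and integrate in $s$. This bounds the derivatives of order $k$ of $E$ in $(x_1,z')$. Those involving $\partial_s$ are bounded by \eqref{tan} and \eqref{hE}.
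\end{proof}

\subsection{Well posedness of the linearized equations}

\subsubsection{The problem on a fixed domain}\label{sec:frozen}

On a fixed domain $\mathcal O_\eps(\omega,h)$, consider
\begin{equation}\label{frozen}
(w_t,\varphi)+a(w,\varphi)-(r,\dv\varphi)=\ell(\varphi)\quad(\varphi\in V),\qquad\dv w=\sigma .
\end{equation}
We say that $(\ell,\sigma)\in\F([0,T])$ and $w_0\in V$ \emph{match} if $\dv w_0=\sigma(0)$ and if $\ell(0)-a(w_0,\cdot)$ coincides on $V_0$ with $(w_1',\cdot)$ for some $w_1'\in PL^2$. We then call
$$w_1=w_1'+\partial_t(R\sigma)(0)$$
the \emph{acceleration} of the data. It belongs to $L^2$, because $R\sigma_t\in L^2(H^1)\cap H^1(W')$ by Proposition \ref{pr:korn} (iii). Matching data form a Banach space $\mathbb D$, with norm $\|(\ell,\sigma)\|_\F+\|w_0\|_1+\|w_1\|_0$.

\begin{proposition}\label{pr:frozen}
Let $I=[t_0,t_1]$ have length at most $T$. Every solution $\bw\in\E(I)$ of \eqref{frozen} satisfies
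\begin{equation}\label{estfrozen}
\|\bw\|_{\E(I)}\lesssim\|(\ell,\sigma)\|_{\F(I)}+\|w(t_0)\|_1+\|w_t(t_0)\|_0 ,
\end{equation}
with a constant independent of $I$. For data in $\mathbb D$, there is a unique solution in $\E([0,T])$ with $w(0)=w_0$, and it satisfies $w_t(0)=w_1$.
\end{proposition}

\begin{proof}
Write $w=R\sigma+\tilde w$ with $\tilde w\in V_0$. Since $R\sigma$ is orthogonal to $V_0$, the function $y=\tilde w_t$ satisfies
\begin{equation}\label{dt}
(y_t,\varphi)+a(y,\varphi)=\ell_t(\varphi)-a(R\sigma_t,\varphi),\qquad\varphi\in V_0 .
\end{equation}
The energy estimate and Proposition \ref{pr:korn} (i) bound $y$ in $L^\infty(L^2)\cap L^2(H^1)$, and then $y_t$ in $L^2(V_0')$. For $\varphi\in W$ we have $(y_t,\varphi)=(y_t,P\varphi)$, so $y_t$ is bounded in $L^2(W')$. With Proposition \ref{pr:korn} (iii), this bounds $w_t$ in $L^2(H^1)$ and $w_{tt}$ in $L^2(W')$, hence $w_t$ in $L^\infty(L^2)$. Proposition \ref{pr:korn} (ii), applied to the time derivative of \eqref{frozen}, bounds $r_t$ in $L^2(L^2)$. The remaining norms follow from Proposition \ref{pr:stokes} with $k=1,2$ and data $\ell+(w-w_t,\cdot)$.

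For existence, solve \eqref{dt} with $y(0)=w_1'$ by Galerkin's method, and put
$$w=w_0+R(\sigma-\sigma(0))+\int_0^ty .$$
The first equation of \eqref{frozen} holds on $V_0$ at $t=0$, because the data match. By \eqref{dt} it holds on $V_0$ for all $t$. Proposition \ref{pr:korn} (ii) provides $r$, and the argument above gives the regularity.
\end{proof}

Let $\mathcal A\ge0$ be the self-adjoint operator on $PL^2(\mathcal O_\eps(\omega_0,h_0))$ associated with the form $a$ on $V_0$. By Proposition \ref{pr:stokes}, its domain is the set of admissible velocities. Integration by parts gives
$$\mathcal Au=P\big(-\nu\Delta u+\nabla(2\nu\,n\cdot D(u)n)\big),$$
where $n$ is the normal to the upper boundary, extended independently of $x_3$. Hence $\|\mathcal Au\|_0\lesssim\|u\|_2$.

\subsubsection{The full linear problem}

In this part and in Step 1 of Section \ref{sec:nl}, the reference state $(\xi^a,q^a)$ is either the approximate solution or the pair $({\rm id},0)$. We write
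$$\xi=\xi^a+\zeta,\qquad\zeta=\int_0^tw,\qquad q=q^a+r,$$
and expand
$$\Phi(\xi,q)=\Phi^a+L\bw+\mathcal Q(\bw),$$
where $\Phi^a=\Phi(\xi^a,q^a)$, $L$ is linear and $\mathcal Q$ is at least quadratic in $\bw=(w,r)$.

We first record the structure of $\Phi$. The functional $\ell$ is the sum of $(f,\varphi)$, of $(\Sigma,\nabla\varphi)$, and of a bottom term with density $G$ as in Lemma \ref{le:trace}, where
\begin{equation}\label{struct}
\begin{aligned}
f&=c_0\,\xi_{tt}+\eps\,c_0\,(\xi_t\otimes\xi_t)+c\,\nabla\mathcal H+c\,(\nabla\xi_t,\xi_t,q),\\
\Sigma&=c\,(\nabla\xi_t,\xi_t,q),\qquad G=c\,\xi_t .
\end{aligned}
\end{equation}
Here $c_0$ stands for smooth tensor functions of $\xi_H$, and $c$ for smooth tensor functions of $(\xi_H,\nabla\xi)$, with bounds uniform in $\eps$.

For the constraint, write $\det\nabla\xi=\mathcal D(\xi,\xi,\xi)$ with $\mathcal D$ symmetric and trilinear. Piola's identity gives
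\begin{equation}\label{piola}
\mathcal D(\xi^1,\xi^2,\xi^3)=\dv\big(\Lambda(\nabla\xi^1,\nabla\xi^2)\,\xi^3\big),
\end{equation}
with $\Lambda$ bilinear. If the three fields are tangent to the bottom, so is the field in parentheses. Its norm in $W'$ then bounds the norm of \eqref{piola} in $\Pi'$. We always apply \eqref{piola} with the most time derivatives on $\xi^3$, in the formula
\begin{equation}\label{stt}
\sigma_{tt}=3\mathcal D(\xi,\xi,\xi_{ttt})+18\,\mathcal D(\xi,\xi_t,\xi_{tt})+6\,\mathcal D(\xi_t,\xi_t,\xi_t).
\end{equation}

Let $L_{t_0}$ be the operator \eqref{frozen} on $\mathcal O_\eps(\omega^a(t_0),h^a(t_0))$, carried to $\Omega$ by $\Psi\circ\xi^a(t_0)$. This map preserves volume and has uniformly bounded derivatives, so \eqref{estfrozen} holds for $L_{t_0}$. At time $t$, $L$ equals $L_t$ plus terms of two kinds: terms depending only on $\zeta$, and a force of the form $\eps c_0w$. The second component of $L\bw$ is $\partial_t\dv(\mathsf M\zeta)$, where $\mathsf M$ is the adjugate matrix of $\nabla\xi^a$. For an interval $I\subset[0,T]$ we set
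$$\|\bw\|_I=\|\bw\|_{\E(I)}+\sup_I\|\zeta\|_3,\qquad [\bw]_I=(|I|^{1/2}+\eps)\|\bw\|_{\E(I)}+\sup_I\|\zeta\|_3 .$$
Note that $\sup_I\|\zeta\|_3\le\|\zeta(t_0)\|_3+|I|^{1/2}\|\bw\|_{\E(I)}$ if $t_0=\min I$.

We claim that
\begin{equation}\label{LL}
\|(L-L_{t_0})\bw\|_{\F(I)}\lesssim[\bw]_I,\qquad t_0=\min I .
\end{equation}
The coefficients of $L_t-L_{t_0}$ are $O(|I|)$, together with their space derivatives. When a time derivative falls on one of them, what remains is controlled at each time by $\|w\|_2+\|w_t\|_0+\|r\|_1$. Its norm in $L^2(I)$ therefore gains $|I|^{1/2}$. The terms in $\zeta$ are bounded in $\Y^2\times H^2$ by $\|\zeta\|_3$. Their time derivatives, in the norms required by $\F$, are bounded at each time by $\|\zeta\|_3+\|w\|_2+\|w_t\|_0$. The force $\eps c_0w$ is $O(\eps)\|\bw\|_{\E(I)}$. This proves \eqref{LL}.

Next we examine $t=0$, where $\zeta=0$. For both $(L-L_0)\bw$ and $\mathcal Q(\bw)$, the following hold at $t=0$.
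\begin{itemize}
\item The first component is an $L^2$ force, determined by $w(0)$.
\item The second component vanishes.
\item By \eqref{piola}, the time derivative of the second component is the divergence of a field tangent to the bottom. This field is determined by $w(0)$ and is $O((1+|\nabla w(0)|)|w(0)|)$.
\end{itemize}
Thus, since $R\dv=Q$ on such fields:
\begin{equation}\label{init}
\parbox{0.86\textwidth}{\it the terms $(L-L_0)\bw$ and $\mathcal Q(\bw)$ do not affect the matching of the data; their contribution to the acceleration depends only on $w(0)$ and is $O\big(\|w(0)\|_1(1+\|w(0)\|_2)\big)$.}
\end{equation}
For $(L-L_0)\bw$ alone, the contribution is $O(\|w(0)\|_1)$.

\begin{proposition}\label{pr:lin}
The map $\bw\mapsto(L\bw,w(0))$ is an isomorphism from $\E([0,T])$ onto $\mathbb D$. Its inverse is bounded independently of $\eps$.
\end{proposition}

\begin{proof}
For $s\in[0,1]$ define $L^s$ as follows: evaluate the coefficients of $L$ at time $st$, and multiply by $s$ the terms that do not belong to $L_t$. Then $L^0=L_0$ and $L^1=L$, and the maps $\bw\mapsto(L^s\bw,w(0))$ form a continuous family from $\E$ to $\mathbb D$. Estimate \eqref{LL} holds for $L^s-L_{st_0}$.

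Let $I=[t_0,t_1]$ have a small length, independent of $\eps$ and $s$. Then \eqref{estfrozen} and \eqref{LL} give
$$\|\bw\|_I\lesssim\|L^s\bw\|_{\F(I)}+\|\zeta(t_0)\|_3+\|w(t_0)\|_1+\|w_t(t_0)\|_0 .$$
The left side controls the last three terms at time $t_1$. We iterate over finitely many such intervals. By \eqref{init}, $\|w_t(0)\|_0\lesssim\|w_1\|_0+\|w(0)\|_1$. This yields a uniform a priori estimate. The map is onto for $s=0$ by Proposition \ref{pr:frozen}, hence for $s=1$ by the method of continuity.
\end{proof}

\section{Well posedness and convergence of the full Navier-Stokes equations}

\subsection{Proof of Theorems \ref{th:local} and \ref{th:main}}\label{sec:nl}

In this part, constants may depend on $M$.

\medskip\noindent{\it Step 1: Estimates of the nonlinear terms.}
Let $\bw,\bw'$ range over a bounded subset of $\E([0,T])$, with $\sup\|\zeta\|_3$ and $\sup\|\zeta'\|_3$ small. We claim that, for every interval $I\subset[0,T]$,
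\begin{equation}\label{nl}
\|\mathcal Q(\bw)-\mathcal Q(\bw')\|_{\F(I)}\lesssim\big([\bw]_I+[\bw']_I\big)\|\bw-\bw'\|_I+\big(\|\bw\|_I+\|\bw'\|_I\big)[\bw-\bw']_I .
\end{equation}

By \eqref{prod}, the functions $c$, $c_0$ and $\mathcal H$ are smooth maps of $\zeta\in H^3$ with values in $H^2$. Expand \eqref{struct}, $\sigma$, their first time derivatives, and \eqref{stt}. The terms of order at least two are of three kinds.
\begin{enumerate}
\item A factor that is $O(\|\zeta\|_3)$ in $H^2$ multiplies a term already controlled by $\|\bw\|_I$. Examples are $\nabla w$ and $r$ in $L^2(H^2)\cap L^\infty(H^1)$, $\nabla w_t$ and $r_t$ in $L^2(L^2)$, and $w_{tt}$ in $L^2(W')$. Since $H^2$ multiplies all these spaces, such terms are $O(\sup_I\|\zeta\|_3\,\|\bw\|_I)$.
\item A time derivative has fallen on a coefficient. Up to bounded multipliers, we obtain the products
\begin{itemize}
\item $(w,\nabla w)\otimes(w,\nabla w,r)$ in $L^2$, from $\Sigma_t$, $f_t$ and $\sigma_t$;
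\item $w\otimes w_t$ and $(w,\nabla w)\otimes\nabla^2\zeta$ in $L^2$, from $f_t$;
\item $(w,\nabla w)\otimes w$ in $H^1$, from $G_t$;
\item $\nabla w\otimes w_t$ and $\nabla w\otimes\nabla w\otimes w$ in $W'$, from \eqref{stt} and \eqref{piola}.
\end{itemize}
These are needed only in $L^2$ in time. By \eqref{prod}, they are bounded at each time by products of $\|\zeta\|_3$, $\|w\|_2$, $\|w_t\|_0$ and $\|r\|_1$. They therefore gain a factor $|I|^{1/2}$.
\item The force $\eps c_0(w\otimes w)$ carries a factor $\eps$.
\end{enumerate}
Each term is thus bounded by $[\bw]_I\|\bw\|_I$. For a difference, we change one factor at a time, which gives \eqref{nl}.

\medskip\noindent{\it Step 2: Proof of Theorem \ref{th:local}.}
Take $(\xi^a,q^a)=({\rm id},0)$ and $I=[0,T_0]$. Then $\Phi^a$ is the force $g\nabla(b+h_0)$, which is bounded in $\F$. Given $\bw$ with $w(0)=u_{in}$, solve
$$L_0\tilde\bw=-\Phi^a-(L-L_0)\bw-\mathcal Q(\bw),\qquad\tilde w(0)=u_{in}.$$
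Since $u_{in}$ is in the domain of $\mathcal A$, the data match, by \eqref{init}. Their acceleration is $O(1+M^2)$ and does not depend on $\bw$. On $I$ we have $[\bw]_I\lesssim(T_0^{1/2}+\eps)\|\bw\|_{\E(I)}$. By Proposition \ref{pr:frozen}, \eqref{LL} and \eqref{nl}, the map $\bw\mapsto\tilde\bw$ is a contraction of the set
$$\{\bw:\ w(0)=u_{in},\ \|\bw\|_{\E(I)}\le C(1+M^2)\},$$
provided $T_0$ and $\eps$ are small. This set is not empty, since it contains the solution with right side $-\Phi^a$. The fixed point satisfies \eqref{lag}. Step 6 shows that $\xi(t)$ is an embedding, and uniqueness is proved in Step 5.

\medskip\noindent{\it Step 3: The residual and the initial data.}
From now on $(\xi^a,q^a)$ is the approximate solution. The second component of $\Phi^a$ is zero. After an integration by parts, the first one is $(f^a,B\varphi)$ plus $\eps^{-1}$ times the integral of $\tau\cdot B\varphi$ over the upper boundary. Since $f^a$ is divisible by $z^3$, it is $O(\eps^2)$ in $H^1$, and so is its time derivative. We write
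$$\tau=\tau_3N+\big(\tau_H+\eps\tau_3\nabla(b+h^a),\,0\big).$$
The last vector is $O(\eps^3)$ by Lemma \ref{le:app}, and Lemma \ref{le:trace} applies to it. By the divergence theorem, the contribution of $\tau_3N$ is the normalized integral of the Eulerian divergence of $\tau_3B\varphi$, with $\tau_3$ extended independently of $z$. Therefore
\begin{equation}\label{res}
\|\Phi^a\|_{\F([0,T])}+\|\Phi^a(0)\|_{\Y^2\times H^2}\lesssim\eps^2 .
\end{equation}

Let $w_*$ be the velocity given by Proposition \ref{pr:stokes} for the data $-\Phi^a(0)$. Then $\|w_*\|_3\lesssim\eps^2$. The data $(-\Phi^a,w_*)$ match, and their acceleration is $w_*$. On $V_0$, the first component of $\Phi^a(0)$ is $a(u^a(0),\cdot)$ plus an $L^2$ force. Hence $u^a(0)+w_*$ is in the domain of $\mathcal A$, that is, admissible. This proves the last assertion of Theorem \ref{th:main}.

For any admissible $u_{in}$ we can now write
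$$u_{in}-u^a(0)=w_*+w_\sharp,\qquad w_\sharp\in D(\mathcal A).$$
In case (b) we have $\|w_\sharp\|_2\lesssim\mu$. So the data $(-\Phi^a,w_*+w_\sharp)$ have norm $\lesssim\mu$ in $\mathbb D$. By Proposition \ref{pr:lin}, \eqref{init} and \eqref{nl}, the equation
$$L\bw=-\Phi^a-\mathcal Q(\bw),\qquad w(0)=w_*+w_\sharp,$$
is solved by contraction in a ball of radius $C\mu$ of $\E([0,T])$. This proves existence and the estimates in case (b).

\medskip\noindent{\it Step 4: The initial layer.}
In case (a), $\|w_\sharp\|_2\lesssim1$. Poincar\'e's inequality shows that the vertical velocities are $O(\eps)$ in $L^2$, so $\|w_\sharp\|_0\lesssim e$. By Korn's inequality and $a(w_\sharp,w_\sharp)=(\mathcal Aw_\sharp,w_\sharp)$, we also have $\|w_\sharp\|_1\lesssim e^{1/2}$.

Let $\bw_\ell=(w_\ell,r_\ell)$ solve $L_0\bw_\ell=0$, with $w_\ell(t)=\exp(-t\mathcal A)w_\sharp$, and put $t_*=e^{1/2}$. The spectral theorem and \eqref{estfrozen} give
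$$\|\bw_\ell\|_{\E([0,T])}\lesssim1,\qquad\|\bw_\ell\|_{\E([t_*/2,T])}\lesssim e/t_*=e^{1/2},$$
as well as $\|w_\ell(t)\|_0\lesssim e$ and $\|w_\ell(t)\|_1\lesssim e^{1/2}$ for all $t$. In particular $\|w_\ell(t)\|_{L^\infty}\lesssim e^{1/4}=\mu$.

Let $\chi$ be a smooth function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $\bw^1=\chi(t/t_*)\bw_\ell$. The terms in which the cutoff is differentiated have size
$$t_*^{-1/2}e^{1/2}+t_*^{-3/2}e\lesssim\mu$$
in the norms of $\E$ and $\F$. Hence $\|\bw^1\|_\E\lesssim1$ and $\|L_0\bw^1\|_\F\lesssim\mu$. The displacement of $\bw^1$ is $O(t_*^{1/2})=O(\mu)$ in $H^3$ for all times. Using \eqref{LL} on $[0,t_*]$, and the fact that only the terms in $\zeta$ survive on $[t_*,T]$, we get $\|L\bw^1\|_{\F([0,T])}\lesssim\mu$.

We look for $\bw=\bw^1+\bw^2$, with
$$L\bw^2=-\Phi^a-L\bw^1-\mathcal Q(\bw^1+\bw^2),\qquad w^2(0)=w_*,\qquad\|\bw^2\|_{\E([0,T])}\le\lambda\le1 .$$
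Since $L_0\bw^1=0$ near $t=0$, statement \eqref{init} shows that these data match. Their acceleration is $O(\mu)$ and does not depend on $\bw^2$. We apply \eqref{nl} on two intervals.
\begin{itemize}
\item On $I=[0,t_*]$, every function satisfies $[\,\cdot\,]_I\lesssim\mu\|\cdot\|_{\E(I)}$, and $\|\bw\|_I\lesssim1$.
\item On $I=[t_*,T]$, we have $[\bw]_I\lesssim\|\bw\|_I\lesssim\mu+\lambda$.
\end{itemize}
Thus $\mathcal Q(\bw^1+\bw^2)$ has norm $\lesssim\mu+\lambda^2$ in $\F([0,T])$, and its Lipschitz constant with respect to $\bw^2$ is $\lesssim\mu+\lambda$. By Proposition \ref{pr:lin} we have a contraction for $\lambda=C\mu$, if $\delta$ is small. The bounds on $\bw^1$ and $\bw^2$ give \eqref{err} in case (a).

\medskip\noindent{\it Step 5: Uniqueness.}
Let $\bw$ be the solution constructed above, and let $\bw'$ be another one, equal to it on $[0,t_0]$ for some $t_0\ge0$. For elements of $\E$, the functions $w$, $w_t$, $r$ are continuous in time with values in $H^2$, $L^2$, $H^1$. Their values at $t_0$ agree for the two solutions; when $t_0=0$, they are determined by $u_{in}$ through the equations. Hence on $I=[t_0,t_0+s]$, the quantities $\|\bw'\|_I$ and $[\bw']_I$ have the same limits as $\|\bw\|_I$ and $[\bw]_I$ when $s\to0$. The first limit is bounded and the second one is small. Applying \eqref{estfrozen}, \eqref{LL} and \eqref{nl} to the difference, we get $\|\bw-\bw'\|_I\le\frac12\|\bw-\bw'\|_I$ for small $s$. So $\bw'=\bw$ on the whole interval.

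\medskip\noindent{\it Step 6: Return to Eulerian variables and proof of Corollary \ref{cor}.}
In both theorems, $\zeta=\xi-\xi^a$ is small in $H^3$, hence in $C^1(\overline\Omega)$. Two points of $\Omega$ can be joined inside $\Omega$ by a path of length comparable to their distance, uniformly in $\eps$. So $\zeta$ has a small Lipschitz constant. Since $\xi^a(t)$ is uniformly bi-Lipschitz, $\xi(t)$ is an embedding. Also $\partial_z\xi_3>0$, so the fluid lies above the bottom. The pair $(\xi,q)$ therefore gives a strong solution of \eqref{ns}, \eqref{bc}.

In the setting of Theorem \ref{th:main}, put $X^\eps(t,x)=\xi_H(t,x,\eps h_0(x))$. By \eqref{err} and Lemma \ref{le:app}, $X^\eps-X=O(\mu)$ in $C^1$, so $X^\eps(t)$ is a diffeomorphism onto its image. The free surface is thus a graph. Its rescaled height above the bottom satisfies
$$h^\eps\circ X^\eps=h_0\,\langle\partial_z\xi_3\rangle=h_0\,\big(J^{-1}+O(\mu)\big),$$
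whereas $h\circ X=h_0J^{-1}$. On $\partial\omega_0$ we have $\nabla(h^\eps\circ X^\eps)=\partial_z\xi_3\,\nabla h_0$, because $\nabla_x\xi_3=0$ on the bottom. This gives the estimate on the slope. The estimate on the velocity is contained in \eqref{err} and Lemma \ref{le:app}. \qed

\subsection{Proof of Theorem \ref{th:sw}}\label{sec:sw}

Let $\mathsf H^k$ be the space of functions on $\omega_0$ whose derivatives up to order $k$ are in $L^2(h_0\,dx)$. It is the subspace of $H^k(\Omega_1)$ of functions independent of $\tilde z$, so the product rules of three-dimensional Sobolev spaces apply. Let $\mathsf Y^0=(\mathsf H^1)'$. For $k\ge1$, let $\mathsf Y^k$ consist of the functionals $\int h_0(f\cdot\varphi+\Sigma:\nabla\varphi)$ with $f\in\mathsf H^{k-1}$ and $\Sigma\in\mathsf H^k$. Put
$$a_0(v,\varphi)=\int_{\omega_0}2\nu h_0\,(D(v)+\dv v\,I):\nabla\varphi+\gamma\,v\cdot\varphi .$$

\smallskip\noindent{\it The elliptic problem.} By Korn's inequality on $\Omega_1$, the equation $\int h_0v\cdot\varphi+a_0(v,\varphi)=\ell(\varphi)$ has a unique solution in $\mathsf H^1$. We claim that $\|v\|_{\mathsf H^{k+1}}\lesssim\|\ell\|_{\mathsf Y^k}$ for every $k\ge1$. Apply Proposition \ref{pr:stokes} with $b=0$, $\sigma=0$, and the same horizontal data $f,\Sigma$. The means $\langle u_H^\eps\rangle$ of the solutions are bounded in $\mathsf H^{k+1}$. Test with the divergence free field $(\varphi(x),-z\dv\varphi)$, where $\varphi$ is smooth, and use $\partial_zu_3^\eps=-\dv_xu_H^\eps$. Letting $\eps\to0$ shows that every weak limit of the means equals $v$. The claim follows.

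\smallskip\noindent{\it The linear evolution.} Fix a large integer $n$, and consider functions on $(-\infty,T)$ that vanish for $t<0$, where $T\le1$. The operator $v\mapsto\int h_0v_t\cdot\varphi+a_0(v,\varphi)$ has an inverse, bounded uniformly in $T$,
$$\bigcap_{i=0}^nH^i_t(\mathsf Y^{2n-2i})\longrightarrow\bigcap_{i=0}^nH^i_t(\mathsf H^{2n+1-2i}).$$
Indeed, the energy estimate bounds $\partial_t^nv$ in $L^2(\mathsf H^1)$, and the elliptic estimate then bounds $\partial_t^{n-1}v,\dots,v$ in turn.

\smallskip\noindent{\it The nonlinear problem.} With $A=(\nabla X)^{-1}$, system \eqref{sw} reads
\begin{multline*}
\int_{\omega_0}h_0\big(X_{tt}+g\nabla b(X)\big)\cdot\varphi+\gamma JX_t\cdot\varphi\\
+\int_{\omega_0}h_0\Big(2\nu\,{\rm sym}(\nabla X_tA)+\big(2\nu\,{\rm tr}(\nabla X_tA)-\tfrac{gh_0}{2J}\big)I\Big):(\nabla\varphi\,A)=0 .
\end{multline*}
Since $U_0$ is compatible, the Taylor polynomial $\bar X$ of degree $n+2$ in $t$ is smooth on $\overline\omega_0$. It solves the equation up to $O(t^{n+1})$ in every $\mathsf Y^k$. We look for $X=\bar X+\int_0^tv$, with $v$ in the unit ball of the solution space above, and put everything except the linear operator on the right side.

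The right side then has norm and Lipschitz constant $O(T^{1/2})$ in the data space. To see this, note that $\partial_t^i\nabla\int_0^tv$ is $O(T^{1/2})$ in $L^\infty(\mathsf H^{2n-2i})$ for $i\le n$. Multiplication maps $\mathsf H^{2n-2i}\times\mathsf H^{2n-2l}$ into $\mathsf H^{2n-2i-2l}$ when $i+l\le n$. The coefficients built from $\bar X$ differ from their initial values by $O(T)$. When a time derivative falls on one of them, $v$ carries one time derivative less, and Poincar\'e's inequality in time gives a factor $T$. The friction term is estimated by Lemma \ref{le:trace}. At the top order it involves $\partial_t^{n-1}v$ in $L^2(\mathsf H^2)$, which is $O(T^{1/2})$ by interpolation between $L^2(\mathsf H^1)$ and $L^2(\mathsf H^3)$.

For small $T$ we obtain a fixed point. It belongs to $H^n((0,T)\times\Omega_1)\subset C^{n-3}$, and $X(t)$ is close to the identity in $C^1$. Taking $n\ge m+3$ proves the theorem. \qed

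\section{Conclusion}

We have shown that the viscous shallow-water equations remain a correct description of the Navier-Stokes flow where the depth vanishes, for as long as their solution is regular. They give the position of the shoreline and the rescaled contact angle, without a precursor film or an additional law at the contact line.

The contact angle is an outcome of the dynamics. Along a particle of the shoreline, the mass equation gives
$$\frac d{dt}|\nabla h|=-|\nabla h|\,\big(n\cdot D(U)n+\dv U\big),$$
where $n$ is the outer normal to $\omega(t)$. With \eqref{robin}, this becomes
$$\frac d{dt}|\nabla h|=\frac\gamma{2\nu}\,U\cdot n .$$
This is the shallow-water form of a kinematic identity obtained by {\sc M. Fricke}, {\sc M. K\"ohne} and {\sc D. Bothe} \cite{FKB} for Navier-Stokes flows that are assumed regular at the contact line. When $\gamma>0$, an advancing front steepens. A particle of the shoreline cannot retreat by a net normal distance larger than $2\nu|\nabla h_0|/\gamma$ while the solution stays regular.

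Our results are limited to small contact angles and to finite time intervals on which the slope at the shoreline stays positive. They do not describe the film that may be left behind when this slope tends to zero, nor the merging of two wet regions. The exponent $1/4$ in case (a) of Theorem \ref{th:main} is probably not optimal. The no-slip condition, for which the contact line cannot slide, would require a different analysis near the edge.

\end{document}
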